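\documentclass{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{ThmAlpha}{Theorem}
\renewcommand{\theThmAlpha}{\Alph{ThmAlpha}}
\newtheorem*{MainThm}{Main Theorem}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Gr}{\mathrm{Gr}}
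\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Nbar}{\overline{\mathbb{N}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{The chromatic types of compact functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which sequences of chromatic types occur among the Goodwillie derivatives of a compact torsion functor from finite spectra to $p$-local spectra. The functor is not assumed to be polynomial. Besides the inequalities that Arone, Barthel, Heard and Sanders found for excisive functors, there is exactly one further constraint: the type of the $k$-th derivative is eventually periodic in $k$, with a period of the form $p^a(p-1)$. The derivatives therefore give rise to prime tensor ideals indexed by $p$-adic weights, and we find all inclusions among them. The main ingredient is a form of James periodicity for arbitrary finite diagrams of finite spectra, proved using the chromatic Nullstellensatz. At height zero there is no such regularity: the rational derivatives of compact functors encode Hilbert's tenth problem.
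\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Goodwillie calculus \cite{Goo} assigns to a functor $F\colon\Sp^c\to\Sp$ from finite spectra to spectra a tower of polynomial approximations
\[
F\to\cdots\to P_dF\to\cdots\to P_2F\to P_1F,
\]
whose layers are governed by spectra $\partial_1F,\partial_2F,\ldots$, the derivatives of $F$. Fix a prime $p$ and let $\cF$ be the category of reduced functors $\Sp^c\to\Sp_{(p)}$. Its compact objects are those built from the functors $X\mapsto\Sigma^\infty\Omega^\infty(y\otimes X)$, with $y$ finite, by finitely many shifts, cones and retracts. The derivatives of a compact functor are finite $p$-local spectra, so $F$ has a \emph{type function}
\[
\type_F\colon\N=\{1,2,\ldots\}\to\{0,1,\ldots,\infty\},\qquad k\mapsto\inf\{n\mid K(n)_*\partial_kF\ne0\}.
\]

Arone, Barthel, Heard and Sanders \cite{ABHS} proved that the first $d$ values of this function classify compact $d$-excisive functors up to tt-equivalence, that is, up to generating the same thick ideal under Day convolution. They also found the values which occur. These are the \emph{admissible} ones, satisfying
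\[
f(k)\le f(l)+\delta_p(k,l)\qquad\text{whenever $k>l$ and $k\equiv l\bmod p-1$}.
\]
Here $\delta_p(k,l)$ is $1$ if $l$ is at least the base $p$ digit sum of $k$, and is $2$ otherwise.

The functors that one expands in a Taylor tower, beginning with $\Sigma^\infty\Omega^\infty$, are usually not polynomial. A compact functor is specified by a finite amount of data and has infinitely many derivatives. These must obey laws which no finite stage of the tower can see. For instance, all of the uncountably many functions $\N\to\{1,2\}$ are admissible, while there are only countably many compact functors.

In this paper we find these laws at all positive heights. Call a function $f$ on $\N$ \emph{$p$-periodic} if there is an $a\ge0$ with $f(k+p^a(p-1))=f(k)$ for all large $k$. Call $F$ \emph{torsion} if $\Q\otimes F=0$. Call two compact functors \emph{Taylor equivalent} if their $d$-excisive approximations are tt-equivalent for every $d$.

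\begin{MainThm}
Taking type functions gives a bijection
\[
\left\{\begin{matrix}\text{Taylor equivalence classes of}\\ \text{compact torsion functors }\Sp^c\to\Sp_{(p)}\end{matrix}\right\}
\xrightarrow{\ \sim\ }
\left\{\begin{matrix}f\colon\N\to\{1,2,\ldots,\infty\}\\ \text{admissible and $p$-periodic}\end{matrix}\right\}.
\]
\end{MainThm}

This is Theorem~\ref{thm:main}. It applies to an arbitrary compact functor $F$ through $F/p$, whose type function is $\max(1,\type_F)$.

For an example, let $p=2$ and suppose that $\partial_1F$ has type $1$. The largest admissible function with this initial value is $2$ at $k=2,4,8,\ldots$ and $3$ at every other $k>1$. Each of its initial segments is realized by a compact excisive functor, but no compact functor realizes all of it. On the other hand, some compact functor has type $1$ at $k=1$, type $2$ at all even $k$, and type $3$ at all odd $k>1$.

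\subsection*{Further details}
The derivatives of a compact functor are weighted colimits of the smash powers of a single finite diagram. Periodicity thus follows from a statement which does not mention calculus (Theorem~\ref{thm:periodicity} and Corollary~\ref{cor:periodicity}).

\begin{ThmAlpha}\label{thmA}
Let $y$ be a diagram of finite spectra indexed by a finite simplicial set, and let $1\le n<\infty$. The set of $k$ for which $\colim(y^{\otimes k})$ is $K(n)$-acyclic is $p$-periodic. The same holds for every weighted colimit, with a period that depends only on $y$ and $n$.
\end{ThmAlpha}

If $y$ is the fibrewise one-point compactification of the tautological line bundle on $\mathbb{RP}^m$, the colimits are the stunted projective spaces $\mathbb{RP}_k^{k+m}$. The conclusion then follows from James periodicity \cite{Jam}. In general the maps in $y$ are not invertible, and the colimits grow exponentially with $k$.

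A $p$-periodic function extends continuously to the compactification
\[
\Nbar=\N\sqcup\cW,\qquad \cW=\lim_a\Z/p^a(p-1)\cong\Z_p\times\Z/(p-1),
\]
of $\N$ by the space of $p$-adic weights. So one can ask whether the derivative of order $\kappa\in\cW$ is $K(n)$-acyclic. The function $\delta_p$ extends to $\Nbar$ by means of $p$-adic digit sums (Definition~\ref{def:delta}), and we obtain the following part of the Balmer spectrum \cite{Bal} of $\cF^c$ (Theorem~\ref{thm:primes}).

\begin{ThmAlpha}\label{thmB}
For $\kappa\in\Nbar$ and $1\le n\le\infty$, the subcategory
\[
\cP(\kappa,n)=\{F\in\cF^c\mid K(n)_*\partial_kF=0\text{ for all $k\in\N$ near $\kappa$}\}
\]
is a prime ideal. These primes form the closure of those with $\kappa\in\N$ in the constructible topology of $\Spc(\cF^c)$. We have $\cP(\kappa,n')\subseteq\cP(\lambda,n)$ if and only if $\delta_p(\kappa,\lambda)<\infty$ and $n'\ge n+\delta_p(\kappa,\lambda)$.
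\end{ThmAlpha}

In particular, each positive finite height carries a Cantor set of primes at infinity. At height $\infty$ it collapses to $p-1$ points.

The restriction to positive heights cannot be removed (Theorem~\ref{thm:rational}).

\begin{ThmAlpha}\label{thmC}
For every $Q\in\Z[x_1,\ldots,x_m]$ there is a compact functor $F$ such that $\Q\otimes\partial_kF\ne0$ precisely when $Q$ has a zero in positive integers with sum $k$.
\end{ThmAlpha}

\subsection*{Outline of the proof of Theorem~\ref{thmA}}
We pass to the diagram $Y=E\otimes y$ of modules over Lubin--Tate theory. Suppose first that all maps in $Y$ are equivalences. High $p$-th powers of invariant polynomials then lift to global sections of a free commutative algebra on $Y$. Inverting such a section gives a periodic algebra. As a sequential colimit, each graded piece of it can be computed from any infinite set of tensor powers in one residue class. Descent along this algebra recovers the other tensor powers in that class.

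For a general diagram there are no such sections, since a map can lower the rank. We therefore filter by rank, using the diagram $V$ of finite vector spaces given by Morava $K$-theory. Modulo ranks greater than $s$, the Grassmannian of $s$-planes in $V$ is idempotent under the smash product. This lets a power of the determinant take the place of the missing section. We compare it with the antisymmetrization of $Y^{\otimes s}$, which vanishes at the same geometric points. The comparison rests on the chromatic Nullstellensatz of Burklund, Schlank and Yuan \cite{BSY}. A descending induction on $s$ completes the argument.

For the converse half of the Main Theorem we need functors with prescribed behaviour at infinitely many derivatives. We start from Kuhn's telescopic splitting theorem for $\Sigma^\infty\Omega^\infty$ \cite{Kuh06}. Pontryagin products of the resulting idempotents act on $\partial_k$ by multinomial coefficients, and these read off the $p$-adic digits of $k$.

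\subsection*{Complements}
\subsubsection*{Earlier work}
The closest result is the classification in \cite{ABHS}, which we use as an input. Barthel, Hilman and Konovalov \cite{BHK} have since given a symmetric monoidal description of $d$-excisive functors as Mackey functors. For finite $G$-spectra, the possible type functions are now known for all finite groups \cite{BHLM,OAI}. Each of these results concerns finitely many derivatives, or finitely many subgroups, at a time.

The filtration by rank and the Grassmannian functors are familiar from generic representation theory \cite{Kuh94,Dja}. Our lifting of $p$-th powers adapts the arguments of Hopkins and Smith \cite[Section 3]{HS} and of Quillen \cite{Qui}.

\subsubsection*{What is not classified}
We do not compute all of $\Spc(\cF^c)$, and Taylor equivalence is coarser than tt-equivalence in $\cF^c$. For example, multiplication by a prime $\ell\neq p$ on the variable induces a self-map of $\Sigma^\infty\Omega^\infty$. Its cone is nonzero and has trivial $p$-local Taylor tower.

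\subsection*{Frequently used notation}
\begin{itemize}[leftmargin=*]
\item Day convolution is written $\circledast$. The symbol $\otimes$ denotes the pointwise product of functors or diagrams.
\item Functors are implicitly $p$-localized. We put $\langle y\rangle=\Sigma^\infty\Omega^\infty(y\otimes-)$, $\one=\langle\bS\rangle$ and $\one(j)=\one^{\otimes j}$. A map $g\colon y\to y'$ induces $[g]\colon\langle y\rangle\to\langle y'\rangle$.
\item We put $K(\infty)=H\Fp$. Our primes are indexed by the height of the Morava $K$-theory, which differs by one from the convention of \cite{ABHS}.
\end{itemize}

\part{Categorical and chromatic foundations}

\section{Compact functors and finite diagrams}

\begin{Rem}\label{rem:basics}
We use the following facts from \cite{ABHS}. The category $\cF$ is presentably symmetric monoidal under $\circledast$, with unit $\one$. It is generated by the compact dualizable objects $\langle y\rangle$, and $\cF^c$ is closed under $\otimes$. We have $P_dF\simeq F\circledast P_d\one$ and $P_d\one(d+1)=0$, and $P_d$ sends compact functors to compact $d$-excisive functors. Each $\partial_k$ is symmetric monoidal and preserves colimits. Hence
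\begin{equation}\label{eq:lattice}
\type_{F\oplus G}=\min(\type_F,\type_G),\qquad\type_{F\circledast G}=\max(\type_F,\type_G).
\end{equation}
The $k$-th cross-effect of $\langle y\rangle$ is $\bigotimes_i\langle y\rangle(X_i)$. Multilinearizing gives an equivalence
\begin{equation}\label{eq:derivative}
\partial_k\langle y\rangle\simeq y^{\otimes k},
\end{equation}
natural in $y$. Taking cross-effects in $y$ and extending by colimits gives the natural Leibniz rule
\begin{equation}\label{eq:leibniz}
\partial_k(F_1\otimes\cdots\otimes F_m)\simeq\bigoplus_{\sigma\colon\{1,\ldots,k\}\twoheadrightarrow\{1,\ldots,m\}}\ \bigotimes_{i}\partial_{|\sigma^{-1}(i)|}F_i .
\end{equation}
\end{Rem}

\begin{Thm}[{\cite[Main Theorem]{ABHS}}]\label{thm:ABHS}
The type function of a compact functor is admissible. Two compact functors are Taylor equivalent if and only if their type functions agree.
\end{Thm}

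\begin{Prop}\label{prop:diagram}
For $F\in\cF^c$ there are a finite simplicial set $\cD$, a diagram $y\colon\cD\to\Sp^c$ and a weight $w\colon\cD^{\mathrm{op}}\to\Sp_{(p)}$ such that $\partial_kF\simeq w\otimes_{\cD}y^{\otimes k}$ for all $k\ge1$.
\end{Prop}

\begin{proof}
By Spanier--Whitehead duality, $\cF$ is a direct factor of the category of presheaves of $p$-local spectra on $\Sp^c$. The other factor consists of the constant presheaves. By \eqref{eq:derivative}, $\partial_k$ is the colimit-preserving extension of $y\mapsto y^{\otimes k}$. Write a small model of $\Sp^c$ as the union of its finite simplicial subsets. The formation of compact presheaves commutes with filtered colimits, so $F$ is left Kan extended from a presheaf $w$ on one such subset $\cD$. Let $y$ be its inclusion.
\end{proof}

\begin{Rem}
It is suggested in \cite[Section 2]{ABHS} that $P_d$ is not a finite localization of the whole functor category. It is in fact finite. For each strongly cocartesian $(d+1)$-cube in $\Sp^c$, take the total cofibre of the associated cube of corepresentable functors. These objects are compact, and by the Yoneda lemma their right orthogonal consists of the $d$-excisive functors. Thus the Balmer spectra of the categories of compact $d$-excisive functors are subspaces of $\Spc(\cF^c)$.
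\end{Rem}

\section{Points and nilpotence}

\begin{Not}\label{not:E}
Fix $1\le n<\infty$. Let $E$ be the Lubin--Tate theory of a height $n$ formal group over $\Fp$, and let $E(L)$ be its extension to a perfect $\Fp$-algebra $L$. Let $K=E/\mathfrak m$, an associative $E$-algebra with $\pi_*K=\Fp[u^{\pm1}]$. Unadorned tensor products of $E$-modules are formed over $E$.

By a theorem of Burklund \cite{Bur}, there is a generalized Moore spectrum $\M$ of type $n$ with an $\mathbb E_4$-ring structure. The $E$-modules $\M\otimes E$ and $K$ generate the same thick subcategory. If $L$ is a perfect field, $\pi_0(\M\otimes E(L))$ is a local ring with residue field $L$. Its maximal ideal is nilpotent, of an order independent of $L$. For a commutative $E$-algebra $S$, the homotopy category of $\M\otimes S$-modules is symmetric monoidal.
\end{Not}

\begin{Def}
A \emph{point} of a commutative $E$-algebra $S$ is a map of commutative $E$-algebras $\xi\colon S\to E(L)$, where $L$ is a perfect field. For an $S$-module $N$ we put $N_\xi=\pi_*(K\otimes E(L)\otimes_SN)$. A class $z$ in $\pi_0(K\otimes S)$ or in $\pi_0(\M\otimes S)$ has a \emph{value} $z(\xi)\in L$. An $S$-module is \emph{small} if it lies in the thick subcategory generated by $K\otimes S$.
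\end{Def}

\begin{Lem}\label{lem:thick}
Let $\phi$ be a map of $S$-modules. The modules $N$ such that $N\otimes_S\phi^{\otimes j}=0$ for some $j$ form a thick subcategory. There is an integer $j_0$, independent of $S$ and $\phi$, such that $K\otimes\phi=0$ implies $\M\otimes\phi^{\otimes j_0}=0$.
\end{Lem}

\begin{proof}
If $j'$ and $j''$ work for the outer terms of a cofibre sequence, then $j'+j''$ works for the middle term. For the second claim, build $\M\otimes E$ from $K$ in finitely many steps.
\end{proof}

\begin{Thm}[Burklund--Schlank--Yuan]\label{thm:BSY}
Let $N$ be a small $S$-module and let $z\in\pi_0N$ vanish in $N_\xi$ for all points $\xi$. Then $z^{\otimes j}=0$ in $\pi_0(N^{\otimes_Sj})$ for some $j$.
\end{Thm}

\begin{proof}
The small modules are the compact $T(n)$-local modules. By \cite[Theorem 5.1]{BSY}, whose construction is carried out in commutative $E$-algebras, there is a map $S\to E(\Lambda)$ with two properties. The ring $\Lambda$ is perfect of Krull dimension zero. A map of small $S$-modules which becomes tensor-nilpotent over $E(\Lambda)$ is tensor-nilpotent.

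The local rings of $\Lambda$ are perfect fields. So the localizations of the $\Lambda$-module $\pi_*(K\otimes E(\Lambda)\otimes_SN)$ are of the form $N_\xi$, and $z$ vanishes in this module. By Lemma~\ref{lem:thick}, the map $\M\otimes z\colon\M\otimes S\to\M\otimes N$ is tensor-nilpotent over $E(\Lambda)$, hence over $S$. The same lemma now gives $N\otimes_Sz^{\otimes j}=0$ for some $j$, and so $z^{\otimes(j+1)}=0$.
\end{proof}

\begin{Rem}\label{rem:nil}
Applying the theorem to $\Hom_S(N,N)$ shows that a self-map of a small module is nilpotent if it is zero on every $N_\xi$. Likewise a class in $\pi_0(\M\otimes S)$ is nilpotent if all its values are zero, since a fixed power of it vanishes in every $\pi_0(\M\otimes E(L))$. We will combine this with an elementary fact. In a ring in which $p$ is nilpotent, commuting elements with nilpotent difference have equal $p^b$-th powers for large $b$.
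\end{Rem}

From now on $\cD$ is a finite simplicial set. A map of diagrams is \emph{pointwise null} if it is nullhomotopic at each vertex.

\begin{Lem}\label{lem:pointwise}
A composite of $\dim\cD+1$ pointwise null maps in $\Fun(\cD,\Mod_E)$ is null. The same holds for a tensor product of $\dim\cD+1$ such maps.
\end{Lem}

\begin{proof}
Restriction to the skeleta of $\cD$ filters $\Hom(Z,Z')$, naturally in $Z'$. The $j$-th quotient is the product of the spectra $\Omega^j\Hom(Z(\sigma_0),Z'(\sigma_j))$ over the nondegenerate $j$-simplices $\sigma$. Composition with a pointwise null map is zero on these quotients, so it raises the filtration. A tensor product of maps can be written as a composite in which they are applied one at a time.
\end{proof}

\begin{Prop}\label{prop:lifting}
Let $S$ be a $\cD$-diagram of commutative $E$-algebras. Suppose given $z_d\in\pi_0(K\otimes S(d))$ for each vertex $d$, such that $z_d(\xi f)=z_{d'}(\xi)$ for every edge $f\colon d\to d'$ and every point $\xi$ of $S(d')$. Then for all large $a$ there is a class in $\pi_0\lim_{\cD}(\M\otimes S)$ whose component at each $d$ has the values $z_d(\xi)^{p^a}$.
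\end{Prop}

\begin{proof}
It suffices to find one $a$. Suppose first that $\cD$ is a single vertex. Call a self-map of a small module $N$ a $z$-map if, for some $a$, it acts on every $N_\xi$ as the scalar $z(\xi)^{p^a}$. Multiplication by $z$ is a $z$-map of $K\otimes S$, because $z(\xi)$ lifts to $\pi_0E(L)$. The existence of a $z$-map passes to shifts and retracts.

Let $f,f'$ be $z$-maps of $N,N'$ with the same exponent. Composition with $f$ and with $f'$ are commuting self-maps of $\Hom_S(N,N')$ which agree at all points. By Remark~\ref{rem:nil}, after replacing $f$ and $f'$ by $p^b$-th powers we have $f'g=gf$ for every $g\colon N\to N'$. Choose a compatible self-map of $\cone(g)$. At each point it differs from the scalar by a map of square zero, so its $p$-th power is a $z$-map. Thus every small module has a $z$-map. Evaluating a $z$-map of $\M\otimes S$ on $1$ gives the required class.

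In general, we attach one simplex at a time. If $\cD=\cD'\cup_{\partial\Delta^j}\Delta^j$ and $d$ is the first vertex of the new simplex, then
\[
\lim_{\cD}(\M\otimes S)\simeq\lim_{\cD'}(\M\otimes S)\times_{\lim_{\partial\Delta^j}(\M\otimes S)}(\M\otimes S(d)).
\]
Choose suitable classes on the two factors with the same $a$. Their difference on $\partial\Delta^j$ is nilpotent at each vertex by Remark~\ref{rem:nil}, and hence nilpotent by Lemma~\ref{lem:pointwise}. Their $p^b$-th powers therefore agree on $\partial\Delta^j$ for large $b$, and can be glued.
\end{proof}

\begin{Prop}\label{prop:nilpotence}
Let $S$ be a $\cD$-diagram of commutative $E$-algebras and put $A=\M\otimes S$. Let $\phi\colon A\otimes Z\to A$ and $\eta\colon A\to C$ be $A$-linear, where $Z$ is pointwise perfect over $E$ and $C$ is pointwise perfect over $A$. Suppose there is a $j$ such that, at every point of every $S(d)$, one of $\phi^{\otimes j}$ and $\eta^{\otimes j}$ becomes null over $E(L)$. Then $\eta^{\otimes e}\circ\phi^{\otimes e}=0$ for some $e$. Here tensor powers of $A$-linear maps are formed over $A$.
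\end{Prop}

\begin{proof}
The composite $\eta^{\otimes j}\phi^{\otimes j}$ corresponds to a map $f_j\colon Z^{\otimes j}\to C^{\otimes_Aj}$ of diagrams of $E$-modules. At $d$, this is a class in the small $S(d)$-module $\Hom_E(Z(d)^{\otimes j},C(d)^{\otimes_Aj})$ which vanishes at all points. Some tensor power of it over $S(d)$ is zero by Theorem~\ref{thm:BSY}, and hence so is the same power over $A(d)$. After enlarging $j$, the map $f_j$ is thus pointwise null. Lemma~\ref{lem:pointwise} shows that $e=j(\dim\cD+1)$ works.
\end{proof}

If everything is graded, the conclusion holds for graded maps too. Indeed, the graded maps out of $A\otimes Z^{\otimes e}$ form a summand of the ungraded ones.

\part{The periodicity of tensor powers}

\section{Polynomial functions on a diagram}

Fix a diagram $Y$ of perfect $E$-modules indexed by the finite simplicial set $\cD$.

\begin{Cons}\label{cons:sym}
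Put
\[
V=\pi_0(K\otimes Y)\oplus\pi_1(K\otimes Y),\qquad W=K\oplus\Sigma K,\qquad Y_1=Y\otimes W^\vee.
\]
Then $V$ is a diagram of finite $\Fp$-vector spaces. Choose $r\ge1$ with $\dim V(d)\le r$ for all $d$. For $1\le s\le r$ let
\[
S=\bigoplus_{k\ge0}S_k,\qquad S_k=\bigl((Y_1^{\oplus s})^{\otimes k}\bigr)_{h\Sigma_k},\qquad A=\M\otimes S .
\]
Thus $S$ is the free commutative $E$-algebra on $Y_1^{\oplus s}$. Both $S_k$ and $A_k$ lie in the localizing subcategory generated by $Y^{\otimes k}$.

For a perfect field $L$ we have
\[
[Y_1(d),E(L)]=[Y(d),W\otimes E(L)]=\Hom_{\Fp}(V(d),L).
\]
So a point of $S(d)$ is, up to homotopy, a linear map $\xi=(\xi_1,\ldots,\xi_s)\colon V(d)\to L^s$. We call it \emph{regular} if the $\xi_i$ are linearly independent over $L$. Equivalently, $\det(\xi|_U)\ne0$ for some $s$-dimensional subspace $U\subseteq V(d)$. We regard the algebraic symmetric power $\Sym^m(V(d)^{\oplus s})$ as the space of homogeneous polynomials of degree $m$ in $\xi$.
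\end{Cons}

\begin{Rem}\label{rem:reduction}
The map $W\to K\otimes W$ is split injective, since $W$ is a $K$-module. Hence the reduction map
\[
\Hom(V(d),L)\to\Hom(\pi_0(K\otimes Y_1(d)),L),\qquad\xi_i\mapsto\bar\xi_i,
\]
is injective. It is obtained by extension of scalars from the case $L=\Fp$, so it is dual to a surjection $\pi_0(K\otimes Y_1(d))\to V(d)$. Every linear polynomial in $\xi$ is therefore the value of a class in $\pi_0(K\otimes S(d))$, and so is every polynomial. This is the reason for using $Y_1$ in place of $Y$.
\end{Rem}

\begin{Def}
A \emph{discrete functor} is a functor $X$ from finite $\Fp$-vector spaces to finite pointed sets on which the nonzero scalars act trivially. It has \emph{level at least $s$} if $X(U)=*$ whenever $\dim U<s$. We put $[X]=E\otimes\Sigma^\infty X(V)\in\Fun(\cD,\Mod_E)$.
\end{Def}

\begin{Exa}
Let $\Gr_s(U)$ be the set of $s$-dimensional subspaces of $U$. Let $\Fr_s(U)$ be the set of injections $\iota\colon\Fp^s\to U$ up to scalars. We add a base point to both sets. A linear map acts in the evident way when it is injective on the subspace, and gives the base point otherwise. The group $\Gamma=\mathrm{PGL}_s(\Fp)$ acts on $\Fr_s$, freely away from the base point, with quotient $\Gr_s$.
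\end{Exa}

\begin{Prop}\label{prop:frobenius}
Let $X$ be a discrete functor and let $g\colon X(U)\to\Sym^m(U^{\oplus s})$ be a natural map of pointed sets. For all large $a$ there is a map of diagrams $\tilde g\colon[X]\to A_{p^am}$ such that $\tilde g(x)(\xi)=g(x)(\xi)^{p^a}$ for all $x\in X(V(d))$ and all points $\xi$ of $S(d)$.
\end{Prop}

\begin{proof}
The left fibration $\cD'\to\cD$ classified by $X(V)$ is a finite simplicial set, with vertices $(d,x)$. By Remark~\ref{rem:reduction} and Proposition~\ref{prop:lifting}, there is a class with the required values in
\[
\pi_0\lim_{\cD'}A=[E\otimes\Sigma^\infty_+X(V),A].
\]
Restrict it to the summand $[X]$. This does not change the values, since $g(*)=0$.

It remains to see that we may keep only the component of degree $p^am$. We may assume that $L$ is algebraically closed. The Teichm\"uller lift of $t\in\overline{\mathbb F}_p^\times$ has finite order prime to $p$, so it acts on the $k$-th extended power by its $k$-th power. A class $z$ of degree $k$ thus satisfies $z(t\xi)=t^kz(\xi)$. Comparing polynomials in $t$ proves the claim.
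\end{proof}

\begin{Lem}\label{lem:det}
There is a map $\det\colon Y_1^{\otimes s}\to S_s$ whose composite with a point $\xi$ is nonzero on $\pi_*(K\otimes-)$ if and only if $\xi$ is regular.
\end{Lem}

\begin{proof}
Let $i_1,\ldots,i_s\colon Y_1\to S_1$ be the inclusions, and let $\det$ be the sum of the products $\mathrm{sgn}(\sigma)\,i_{\sigma(1)}\cdots i_{\sigma(s)}$ over $\sigma\in\Sigma_s$. By the K\"unneth theorem, the composite induces $\sum_\sigma\mathrm{sgn}(\sigma)\,\bar\xi_{\sigma(1)}\otimes\cdots\otimes\bar\xi_{\sigma(s)}$. This is nonzero exactly when the $\bar\xi_i$ are linearly independent. Now use Remark~\ref{rem:reduction}.
\end{proof}

We also need a graded form of Galois coordinates \cite{CHR}.

\begin{Lem}\label{lem:galois}
Let $z$ be the generic $s\times s$ matrix and let $c\ge0$. There are an integer $b\ge1$ and finitely many homogeneous polynomials $x_i,y_i\in\Fp[z]$, all divisible by $\det(z)$, with the following properties. The $y_i$ have a common degree, congruent to $c(p-1)$ modulo $s(p-1)$. Each $x_iy_i$ has degree $bs(p-1)$. For $\gamma\in\Gamma$,
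\[
\sum_ix_i(z\gamma)\,y_i(z)=\begin{cases}\det(z)^{b(p-1)}&\text{if }\gamma=1,\\0&\text{otherwise.}\end{cases}
\]
\end{Lem}

\begin{proof}
The degree zero part of $\Fp[z,\det(z)^{-1}]$ is the coordinate ring of $\mathrm{PGL}_s$. The map $\mathrm{PGL}_s\times\Gamma\to\mathrm{PGL}_s\times\mathrm{PGL}_s$ given by $(z,\gamma)\mapsto(z\gamma,z)$ is a closed immersion. So there are $x_i,y_i$ of degree zero for which the sum is $1$ if $\gamma=1$ and $0$ otherwise. Laplace expansion writes $1$ as a sum of products of elements of degrees $-1$ and $1$. Taking a power gives $1=\sum_jx_j'y_j'$ with $\deg y_j'=-\deg x_j'=c(p-1)$. Use the pairs $(x_ix_j',y_iy_j')$, and multiply both entries by a large power of $\det(z)^{p-1}$.
\end{proof}

\section{The periodicity theorem}

\begin{Thm}\label{thm:periodicity}
There are integers $\omega=p^a(p-1)$ and $l_0$, depending only on $Y$, with the following property. Let $\mathbf H\colon\Fun(\cD,\Mod_E)\to\Sp$ preserve colimits, put $H=\pi_*\mathbf H(\M\otimes-)$, and let $\kappa\in\Z/\omega$. If $H(Y^{\otimes k})=0$ for infinitely many $k\in\kappa$, then $H(Y^{\otimes l})=0$ for all $l\in\kappa$ with $l\ge l_0$.
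\end{Thm}

\begin{Not}\label{not:period}
Choose $a$ so large that Proposition~\ref{prop:frobenius} applies to the following finitely many natural maps:
\begin{enumerate}[label=(\roman*)]
\item for each $s\le r$, the map $U\mapsto\det(\xi|_U)^{p-1}$ on $\Gr_s$;
\item for each $s\le r$ and $0\le c<s$, the maps $\iota\mapsto x_i(\xi\iota)$ and $\iota\mapsto y_i(\xi\iota)$ on $\Fr_s$, with $x_i,y_i$ as in Lemma~\ref{lem:galois};
\item for $s=r$, the map $v\mapsto v^{p-1}$ on the discrete functor $U\mapsto U^{\oplus r}/\Fp^\times$, pointed at $0$.
\end{enumerate}
The maps in (i) and (ii) are natural because the determinant vanishes when the rank drops. Put $\omega=p^a(p-1)$. Fix $H$ and $\kappa$ such that the set $I=\{k\in\kappa\mid H(Y^{\otimes k})=0\}$ is infinite.
\end{Not}

\begin{Def}
For $s\ge0$ and $w\in\Z/\omega$, let $\cL_s(w)$ be the localizing subcategory generated by the diagrams $[X]\otimes Y^{\otimes l}$, where $l\ge0$ lies in the class $w$ and $X$ has level at least $s$.
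\end{Def}

We have $\cL_s(w)\otimes\cL_0(w')\subseteq\cL_s(w+w')$ and $\cL_{r+1}(w)=0$. The next proposition is the main step.

\begin{Prop}\label{prop:induction}
Let $1\le s\le r$. If $H$ vanishes on $\cL_{s+1}(\kappa)$, then it vanishes on $\cL_s(\kappa)$.
\end{Prop}

\begin{proof}
We drop $s$ from the notation for $\Gr_s$ and $\Fr_s$. The hypothesis is used in the following form.
\begin{itemize}
\item[$(*)$] If $X\to X'$ is an injection of discrete functors which is bijective in dimensions at most $s$, then $H([X]\otimes Z)\cong H([X']\otimes Z)$ for all $Z\in\cL_0(\kappa)$.
\end{itemize}

We work with graded modules over the algebra $A$ of Construction~\ref{cons:sym}, and write $H_k(N)=H(N_k)$. Tensor products of $A$-modules are formed over $A$. Place $Y$ and $Y_1$ in degree $1$. Call a module \emph{pure} if it lies in the localizing subcategory generated by the modules $A\otimes Y^{\otimes l}$. Call it \emph{good} if it lies in the localizing subcategory generated by the modules $A\otimes[X]\otimes Y^{\otimes l}$, where $[X]$ is placed in any degree divisible by $\omega$. Both classes are closed under tensor products. If $N$ is good, then $N_k\in\cL_0(k)$. If $N$ is pure, then $H_k(N)=0$ for $k\in I$.

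Place $[\Gr]$ and $[\Fr]$ in degree $q=s\omega$. Notation~\ref{not:period}(i) and Lemma~\ref{lem:det} give maps of degree zero
\[
\mu\colon J=A\otimes[\Gr]\to A,\qquad\det\colon\Delta=A\otimes Y_1^{\otimes s}\to A .
\]
At a regular point, $\mu$ has an entry which is a unit of $\pi_0(\M\otimes E(L))$, so it is split surjective. At any other point, the entries of $\mu$ lie in the maximal ideal, and $\det^{\otimes j_0}$ is null by Lemmas~\ref{lem:thick} and~\ref{lem:det}.

The diagonal of $\Gr$ gives a map $\mathrm{diag}\colon J\to J\otimes J$ of degree $q$. Since it is cocommutative, we may put
\[
\Theta=(\mu\otimes J)\circ\mathrm{diag}=(J\otimes\mu)\circ\mathrm{diag}\colon J\to J .
\]
Let $N$ be good and $k\in\kappa$. By $(*)$, the map $\mathrm{diag}\otimes N$ induces an isomorphism onto $H_k(J\otimes J\otimes N)$. Therefore
\begin{equation}\label{eq:swap}
H_k(\mu\otimes J\otimes N)=H_k(J\otimes\mu\otimes N).
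\end{equation}

\smallskip\noindent
\emph{Step 1. Let $C=\cone(\mu)$. There is an $e$ such that $H_k(\det^{\otimes e}\otimes C\otimes N)=0$ for all good $N$ and all $k\in\kappa$.}

We suppress $N$. Write the triangle as $J\xrightarrow{\mu}A\xrightarrow{\eta}C\xrightarrow{\beta}\Sigma J$. Let $x\in H_k(J\otimes J\otimes C)$ and put $x'=(J\otimes\mu\otimes C)x$. By \eqref{eq:swap} we have, up to sign,
\[
(J\otimes\beta)x'=(J\otimes\mu\otimes J)(J\otimes J\otimes\beta)x=(J\otimes J\otimes\mu\beta)x=0 .
\]
So $x'=(J\otimes\eta)x''$ for some $x''\in H_k(J)$, and $(\mu\otimes C)x'=\eta\mu x''=0$. This shows that $H_k(\mu^{\otimes2}\otimes C\otimes N)=0$ for all good $N$.

Let $\eta_2\colon A\to\cone(\mu^{\otimes2})$ be the canonical map. We have just shown that $H_k(\eta_2\otimes C\otimes N)$ is injective. Since the target of $\eta_2$ is good, $H_k(\eta_2^{\otimes e}\otimes C\otimes N)$ is injective for every $e$. Now $\eta_2$ is null at regular points and $\det^{\otimes j_0}$ is null at the others. Proposition~\ref{prop:nilpotence} gives $\eta_2^{\otimes e}\circ\det^{\otimes e}=0$ for some $e$, and Step 1 follows.

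\smallskip\noindent
\emph{Step 2. There is a class $\kappa'\in\Z/q$ above $\kappa$ such that, for $N$ pure and $k\in\kappa'$, each element of $H_k(J\otimes N)$ is killed by a power of $\Theta$.}

Let $k\in I$. The module $\Delta^{\otimes e}\otimes N$ is pure, so $H_k$ vanishes on it. Hence $\beta$ maps $H_k(\Delta^{\otimes e}\otimes C\otimes N)$ onto $H_k(\Delta^{\otimes e}\otimes J\otimes N)$. Step 1 then gives $H_k(\det^{\otimes e}\otimes J\otimes N)=0$. In other words, if $\eta'\colon A\to\cone(\det^{\otimes e})$ is the canonical map, then $H_k(\eta'\otimes J\otimes N)$ is injective. The target of $\eta'$ is pure, so $H_k(\eta'^{\otimes j}\otimes J\otimes N)$ is injective for every $j$.

The map $\eta'$ is obtained by smashing a map of $S$-modules with $\M$. At a regular point this map of $S$-modules is killed by $K\otimes-$, by Lemma~\ref{lem:det}. So $\eta'^{\otimes j_0}$ is null there. At the other points a fixed tensor power of $\mu$ is null. Proposition~\ref{prop:nilpotence} gives $\eta'^{\otimes j}\circ\mu^{\otimes j}=0$ for some $j$. We conclude that $H_k(\mu^{\otimes j}\otimes J\otimes N)=0$. As $\Theta^j$ factors through $\mu^{\otimes j}\otimes J$, the map
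\[
\Theta^j\colon H_{k-jq}(J\otimes N)\to H_k(J\otimes N)
\]
is zero for all $k\in I$. Take for $\kappa'$ any class containing infinitely many elements of~$I$.

\smallskip\noindent
\emph{Step 3. Let $J'=A\otimes[\Fr]$. For all $l\ge0$ and $k\in\kappa$, each element of $H_k(J'\otimes Y^{\otimes l})$ is killed by a power of $\Theta$.}

Using the diagonal of $\Fr$, every map $[\Fr]\to A$ defines a multiplication operator on $J'$, and these operators commute. Here $\Theta$ is the operator defined by $[\Fr]\to[\Gr]\to A$. It commutes with $\Gamma$ and with the projection $\mathrm{pr}\colon J'\to J$. Since $J=J'_{h\Gamma}$, there is a transfer $\mathrm{tr}\colon J\to J'$ with $\mathrm{tr}\circ\mathrm{pr}=\sum_{\gamma\in\Gamma}\gamma$.

Choose $0\le c<s$ with $k+c\omega\in\kappa'$. Let $\tilde x_i,\tilde y_i$ be the corresponding operators from Notation~\ref{not:period}(ii), and put
\[
\Psi=\sum_i\tilde x_i\circ\mathrm{tr}\circ\mathrm{pr}\circ\tilde y_i\colon J'\to J'.
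\]
This commutes with $\Theta$. At a vertex $d$, the map $\Psi-\Theta^b$ is a matrix over $\pi_0A(d)$, and all values of its entries are zero by Lemma~\ref{lem:galois}. By Remark~\ref{rem:nil} and Lemma~\ref{lem:pointwise}, it is nilpotent. Some power of $\Theta$ therefore acts as an element of $\Z[\Psi,\Theta]\cdot\Psi$.

Let $x\in H_k(J'\otimes Y^{\otimes l})$. The degree of $\mathrm{pr}(\tilde y_ix)$ lies in $\kappa'$, so a power of $\Theta$ kills it by Step 2. Hence a power of $\Theta$ kills $\Psi x$, and a higher power kills $x$.

\smallskip\noindent
\emph{Step 4. We have $H([\Fr]\otimes Y^{\otimes l})=0$ for all $l\in\kappa$.}

Let $B\in\cL_0(0)$ be the colimit of $J'_q\xrightarrow{\Theta}J'_{2q}\xrightarrow{\Theta}\cdots$. Step 3 says that $H(B\otimes Y^{\otimes l})=0$ for $l\in\kappa$. For any discrete functor $X$, the natural map
\begin{equation}\label{eq:shear}
\Fr\wedge X(\Fp^s)\to\Fr\wedge X,\qquad(\iota,x)\mapsto(\iota,\iota_*x),
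\end{equation}
satisfies the hypotheses of $(*)$ and is compatible with $\Theta$. So $H(B\otimes[X]\otimes Y^{\otimes l})=0$. It follows that $H(B\otimes Z)=0$ for every $Z\in\cL_0(\kappa)$.

Consider the map $J'_q=\M\otimes[\Fr]\to B$. At a vertex $d$, it is the sum over the frames $\iota$ of the unit maps
\[
\M\otimes E\to A(d)[\theta_\iota^{-1}]_0,
\]
where $\theta_\iota$ is the entry of $\mu$ at the image of $\iota$. Choose a point $\xi\colon V(d)\to\Fp^s$ with $\xi\iota$ invertible. It sends $\theta_\iota$ to a unit, and so gives a retraction of this unit map. The fibre $\phi\colon Q\to\M\otimes[\Fr]$ of the map to $B$ is thus pointwise null.

On the other hand, $Q\in\cL_0(0)$, and $H(\phi\otimes Z)$ is an isomorphism for all $Z\in\cL_0(\kappa)$. For $j=\dim\cD+1$, the map $H(\phi^{\otimes j}\otimes Y^{\otimes l})$ is therefore an isomorphism, and it is zero by Lemma~\ref{lem:pointwise}. Since $\M$ is a retract of $\M^{\otimes(j+1)}$, we get $H([\Fr]^{\otimes j}\otimes Y^{\otimes l})=0$. By \eqref{eq:shear} and $(*)$, this group is a nonempty sum of copies of $H([\Fr]\otimes Y^{\otimes l})$.

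\smallskip\noindent
\emph{Step 5. Conclusion.}

Let $X$ have level at least $s$. A non-injective map out of $\Fp^s$ factors through a smaller space, so $X$ sends it to the constant map. Hence $(\iota,x)\mapsto\iota_*x$ defines a natural map
\[
X'=\Fr\wedge_\Gamma X(\Fp^s)\to X,
\]
which is bijective in dimensions at most $s$. It is also injective. Indeed, each $\iota_*$ is injective. If $\iota$ and $\iota'$ have different images, there is a retraction $\rho$ of $\iota$ with $\rho\iota'$ singular, so $\iota_*x=\iota'_*x'$ forces $x=*$.

The diagram $[X']$ is the homotopy orbit object of an action of $\Gamma$ on a sum of copies of $[\Fr]$. Step 4 and $(*)$ now give $H([X]\otimes Y^{\otimes l})=0$ for all $l\in\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodicity}]
By descending induction, $H$ vanishes on $\cL_1(\kappa)$. It remains to remove the discrete factor.

Take $s=r$. Let $\nu\colon A\otimes[X]\to A$ be the map given by Notation~\ref{not:period}(iii), with $[X]$ placed in degree $\omega$. Note that $X$ has level at least $1$. At a point $\xi\ne0$ the map $\eta\colon A\to\cone(\nu)$ is null. At $\xi=0$ the multiplication $A\otimes Y_1^{\oplus r}\to A$ is null. By Proposition~\ref{prop:nilpotence}, there is an $e$ for which the multiplication $(Y_1^{\oplus r})^{\otimes e}\to A_e$ lifts to the degree $e$ part $Z$ of the fibre of $\eta^{\otimes e}$. This fibre is a finite extension of the modules $[X]\otimes\cone(\nu)^{\otimes i}$, so $Z\in\cL_1(e)$. By adjunction the lift gives a map
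\[
\alpha\colon Y^{\otimes e}\to Z\otimes(W^{\oplus r})^{\otimes e},
\]
whose target lies in $\cL_1(e)$.

At a vertex $d$, choose an injection $\xi\colon V(d)\to\Fp^r$. The corresponding map $Y(d)\to W^{\oplus r}$ is injective on $\pi_*(K\otimes-)$. Composing $\alpha(d)$ with $Z(d)\to A_e(d)\xrightarrow{\xi}\M\otimes E$ gives the $e$-th tensor power of this map, smashed with the unit of $\M$. So $\alpha(d)$ is injective on $\pi_*(K\otimes-)$.

Let $\phi\colon Q\to Y^{\otimes e}$ be the fibre of $\alpha$. Then $K\otimes\phi$ is pointwise null. By Lemmas~\ref{lem:thick} and~\ref{lem:pointwise}, we have $\M\otimes\phi^{\otimes j}=0$ for $j=j_0(\dim\cD+1)$. Put $l_0=ej$. If $l\ge l_0$ lies in $\kappa$, then the cone of $\phi^{\otimes j}\otimes Y^{\otimes(l-l_0)}$ lies in $\cL_1(\kappa)$. So this map induces an isomorphism onto $H(Y^{\otimes l})$. It also induces zero, which proves the theorem.
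\end{proof}

\begin{Cor}\label{cor:periodicity}
Theorem~\ref{thmA} holds. Moreover, the type function of a compact torsion functor is $p$-periodic.
\end{Cor}

\begin{proof}
Apply Theorem~\ref{thm:periodicity} to $Y=E\otimes y$ and $\mathbf H=w\otimes_\cD-$, for a weight $w$. Then $H(Y^{\otimes k})=0$ if and only if $w\otimes_\cD y^{\otimes k}$ is $K(n)$-acyclic. In each class modulo $\omega$, this holds either for finitely many $k$ or for all but finitely many. This is Theorem~\ref{thmA}.

Let $F$ be compact and torsion. By Proposition~\ref{prop:diagram}, the set $\{k\mid\type_F(k)>n\}$ is $p$-periodic for each $n\ge1$. By Theorem~\ref{thm:ABHS}, on each class modulo $p-1$ the function $\type_F$ is either identically $\infty$ or eventually bounded. So it takes only finitely many values, and is $p$-periodic.
\end{proof}

\part{The types of compact functors}

\section{Weight space}

We topologize $\Nbar=\N\sqcup\cW$ as the closure of the diagonal copy of $\N$ in the compact space $(\N\cup\{\infty\})\times\cW$. A function on $\N$ is $p$-periodic if and only if it extends to a locally constant function on $\Nbar$. We use the same name for the extension.

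\begin{Def}\label{def:delta}
For $k\in\N$, put $|k|=k$ and let $s_p(k)$ be the base $p$ digit sum of $k$. For $\kappa\in\cW$, put $|\kappa|=\infty$ and let $s_p(\kappa)\in\N\cup\{\infty\}$ be \emph{one more than} the digit sum of the image of $\kappa$ in $\Z_p$. Write $\kappa\succ\lambda$ if $\kappa\ne\lambda$, $\kappa\equiv\lambda\bmod p-1$ and $|\kappa|\ge|\lambda|$. Define
\[
\delta_p(\kappa,\lambda)=\begin{cases}
0&\text{if }\kappa=\lambda;\\
1&\text{if }\kappa\succ\lambda\text{ and }|\lambda|\ge s_p(\kappa);\\
2&\text{if }\kappa\succ\lambda\text{ and }|\lambda|<s_p(\kappa);\\
\infty&\text{otherwise.}\end{cases}
\]
\end{Def}

\begin{Lem}\label{lem:extend}
An admissible $p$-periodic function satisfies $f(\kappa)\le f(\lambda)+\delta_p(\kappa,\lambda)$ for all $\kappa,\lambda\in\Nbar$.
\end{Lem}

\begin{proof}
We may assume that $\kappa\in\cW$ and $\kappa\succ\lambda$. It suffices to find integers $k$ and $l$, arbitrarily close to $\kappa$ and $\lambda$, with $\delta_p(k,l)\le\delta_p(\kappa,\lambda)$. This is clear if $\delta_p(\kappa,\lambda)=2$, so suppose that $\delta_p(\kappa,\lambda)=1$.

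If $\lambda=l\in\N$, the image of $\kappa$ in $\Z_p$ is an integer $k_0\ge0$ with digit sum $t<l$. Choose $m$ with digit sum $l-t$. For large $b$, the integer $k=k_0+p^bm$ has digit sum $l$, and is thus congruent to $\kappa$ modulo $p-1$. These integers converge to $\kappa$.

If $\lambda\in\cW$, choose $k_0$ close to $\kappa$. Then choose $l\ge s_p(k_0)+p-1$ close to $\lambda$, and take $k=k_0+p^b(p-1)$ with $b$ large.
\end{proof}

\section{Functors which separate weights}

We now show that the inequalities of Lemma~\ref{lem:extend} are sharp. The localizations $L_{T(n)}$ and $L_n^f$ are applied pointwise to functors. Since $\partial_k$ preserves colimits, $K(n)_*\partial_k$ inverts pointwise $T(n)$-equivalences.

\begin{Rem}\label{rem:neeman}
Let $\M$ have type $n$. The functor $L_{n-1}^f$ is the finite localization of $\cF$ away from the objects $\M\otimes\langle y\rangle$. The localization theorem of Neeman and Thomason \cite{Nee} has two consequences.
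\begin{enumerate}[label=(\alph*)]
\item If $G$ is compact and $L_{n-1}^fG=0$, then $L_n^fG\simeq L_{T(n)}G$. Indeed, $G$ lies in the thick subcategory generated by the objects $\M\otimes\langle y\rangle$.
\item If $N$ is compact in $L_n^f\cF$, then $N\oplus\Sigma N\simeq L_n^fF$ for some $F\in\cF^c$. We call $F$ a \emph{lift} of $N$. For $i\le n$, the groups $K(i)_*\partial_kF$ and $K(i)_*\partial_kN$ vanish together. If $N$ is torsion, so is $F$.
\end{enumerate}
\end{Rem}

\begin{Thm}[{Kuhn \cite[Theorem 2.5]{Kuh06}}]\label{thm:kuhn}
Let $n,j\ge1$ and $D_j(X)=(X^{\otimes j})_{h\Sigma_j}$. Then $L_{T(n)}D_j$ is a natural retract of $L_{T(n)}\one$.
\end{Thm}

\begin{Cons}\label{cons:theta}
By the Yoneda lemma, a class $\theta\in\pi_0L_{T(n)}\Sigma^\infty\Omega^\infty\bS$ is a self-map of $L_{T(n)}\one$. It acts on $K(n)_*\partial_k\one=K(n)_*$ by a scalar $\hat\theta(k)\in\Fp$. By \eqref{eq:derivative}, $\hat\theta(k)$ is the pairing of $\theta$ with $x^k$, where $x\colon\Sigma^\infty\Omega^\infty\bS\to\bS$ is the tautological cohomotopy class.

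The functor $\one$ is the augmentation ideal of $\Sigma^\infty_+\Omega^\infty$, so loop sum gives product maps $\one(m)\to\one$. The Pontryagin product $\theta_1*\cdots*\theta_m$ is a composite
\begin{equation}\label{eq:factor}
\one\to L_{T(n)}\one(m)\to L_{T(n)}\one,
\end{equation}
whose second map is the localization of this product. The class $x$ is primitive for loop sum, so
\[
(\theta_1*\cdots*\theta_m)^{\wedge}(k)=\sum_{\substack{k_1+\cdots+k_m=k\\k_i\ge1}}\binom{k}{k_1,\ldots,k_m}\prod_i\hat\theta_i(k_i).
\]
Let $e_j$ be the idempotent given by Theorem~\ref{thm:kuhn}. Then $\hat e_j(k)$ is $1$ for $k=j$ and $0$ otherwise. For $\theta=e_{j_1}*\cdots*e_{j_l}*\mathrm{id}$ and $j=j_1+\cdots+j_l$, we obtain
\begin{equation}\label{eq:multinomial}
\hat\theta(k)=\binom{k}{j_1,\ldots,j_l,k-j}\qquad\text{for }k>j,
\end{equation}
and $\hat\theta(k)=0$ for $k\le j$. By Lucas' theorem these functions are $p$-periodic, so they extend to $\Nbar$.
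\end{Cons}

\begin{Prop}\label{prop:separate}
Let $\kappa,\lambda\in\Nbar$ and $1\le n<\infty$. There is a compact torsion functor $F$ with $\type_F(\lambda)\le n$ and $\type_F(\kappa)\ge n+\delta_p(\kappa,\lambda)$.
\end{Prop}

\begin{proof}
Let $\M$ have type $n$, and put $\delta=\delta_p(\kappa,\lambda)$. If $\delta=0$, take $F=\M\otimes\one$.

Suppose that $\delta=\infty$. If $|\kappa|<|\lambda|$, take $F=\M\otimes\one(\kappa+1)$ and use \eqref{eq:leibniz}. Otherwise $\kappa\not\equiv\lambda\bmod p-1$. Choose a primitive root $c$ modulo $p$ and an integer $l\ge1$ congruent to $\lambda$ modulo $p-1$. Take $F=\M\otimes\cone([c]-c^l\colon\one\to\one)$. Its $k$-th derivative is $\M\otimes\bS/(c^k-c^l)$. This has type $n$ if $k\equiv l\bmod p-1$, and is zero otherwise.

Suppose that $\delta=1$. The functions $\hat e_j$ separate each integer from every other point of $\Nbar$. On $\cW$, the function attached to $e_{p^i}*\mathrm{id}$ is the $i$-th $p$-adic digit. Since $\kappa\equiv\lambda\bmod p-1$, one of these functions separates $\kappa$ from $\lambda$. Subtracting a multiple of the identity gives a class $\theta$ with $\hat\theta(\lambda)=0$ and $\hat\theta(\kappa)\ne0$. Take for $F$ a lift of the cone of $\M\otimes\theta$, which is a self-map of $\M\otimes L_{T(n)}\one\simeq L_n^f(\M\otimes\one)$.

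Suppose that $\delta=2$. Then $\lambda=l$ is an integer and $l<s_p(\kappa)$. By Theorem~\ref{thm:kuhn}, $L_n^f(\M\otimes D_l)$ is a retract of $L_n^f(\M\otimes\one)$, so it has a lift $F_0$. We have $K(n)_*\partial_lF_0\ne0$. Put $G=F_0\circledast\one(l+1)$. Since $D_l$ is $l$-excisive, $D_l\circledast\one(l+1)=0$ by Remark~\ref{rem:basics}. Thus $L_n^fG=0$, and Remark~\ref{rem:neeman}(a) gives $L_{n+1}^fG\simeq L_{T(n+1)}G$.

As $l<s_p(\kappa)$, we can choose powers $j_1,\ldots,j_l$ of $p$ such that the number of occurrences of $p^i$ is at most the $i$-th digit of $\kappa$. Put $j=\sum j_i$. Every integer $k$ near $\kappa$ satisfies $k>j$, and the addition $j_1+\cdots+j_l+(k-j)$ involves no carries. By Kummer's theorem, the coefficient \eqref{eq:multinomial} is prime to $p$ for these $k$.

Form $\theta=e_{j_1}*\cdots*e_{j_l}*\mathrm{id}$ at height $n+1$. Convolving the two maps in \eqref{eq:factor} with $F_0$ gives
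\[
F_0\to L_{T(n+1)}G\simeq L_{n+1}^fG\to L_{n+1}^fF_0.
\]
The last map exists because the product $\one(l+1)\to\one$ is defined before localization. We obtain a self-map $\psi$ of $L_{n+1}^fF_0$. It acts on $K(n+1)_*\partial_kF_0$ by $\hat\theta(k)$, which is invertible for $k$ near $\kappa$. It is null on $\partial_l$, since $\partial_lG=0$. Take for $F$ a lift of $\cone(\psi)$.
\end{proof}

\section{The classification and the primes at infinity}

\begin{Thm}\label{thm:main}
A function $f\colon\N\to\{1,2,\ldots,\infty\}$ is the type function of a compact torsion functor if and only if it is admissible and $p$-periodic. The functor is unique up to Taylor equivalence.
\end{Thm}

\begin{proof}
Necessity and uniqueness follow from Theorem~\ref{thm:ABHS} and Corollary~\ref{cor:periodicity}. Let $f$ be admissible and $p$-periodic. Recall that $f$ and the type functions of compact torsion functors are locally constant on the compact space $\Nbar$.

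Fix $\lambda\in\Nbar$ with $f(\lambda)<\infty$. For each $\kappa$, Lemma~\ref{lem:extend} and Proposition~\ref{prop:separate} give a compact torsion functor whose type is at most $f$ at $\lambda$ and at least $f$ on a neighbourhood of $\kappa$. Finitely many of these neighbourhoods cover $\Nbar$. Let $F_\lambda$ be the Day convolution of the corresponding functors. By \eqref{eq:lattice}, we have $\type_{F_\lambda}\ge f$, with equality near $\lambda$. If $f(\lambda)=\infty$, the same holds for $F_\lambda=0$. By compactness again, a finite direct sum of the $F_\lambda$ has type function $f$.
\end{proof}

\begin{Thm}\label{thm:primes}
The subcategories $\cP(\kappa,n)$, for $\kappa\in\Nbar$ and $1\le n\le\infty$, are prime ideals of $\cF^c$. They form the constructible closure of those with $\kappa\in\N$. We have $\cP(\kappa,n')\subseteq\cP(\lambda,n)$ if and only if $\delta_p(\kappa,\lambda)<\infty$ and $n'\ge n+\delta_p(\kappa,\lambda)$.
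\end{Thm}

\begin{proof}
A compact functor $F$ lies outside $\cP(\kappa,n)$ exactly when $\type_{F/p}(\kappa)$ is finite and at most $n$. By Corollary~\ref{cor:periodicity}, this condition is open and closed in $\Nbar\times\{1,2,\ldots,\infty\}$, where the second factor is the one-point compactification. In particular, on any finite set of objects, $\cP(\kappa,n)$ agrees with the prime $\cP(k,n)=\ker K(n)_*\partial_k$ for some integer $k$. So it is a prime ideal. The map $(\kappa,n)\mapsto\cP(\kappa,n)$ is continuous for the constructible topology, which is Hausdorff. Its image is therefore closed, and the primes with $\kappa\in\N$ are dense in it.

The stated inclusions follow from Lemma~\ref{lem:extend}, applied to $\type_{F/p}$. For $n<\infty$, Proposition~\ref{prop:separate} excludes all others. For $n=\infty$, that proposition at height $1$ excludes $\delta_p(\kappa,\lambda)=\infty$. The smash product of $\one$ with a finite spectrum of type $n'+1$ excludes $n'<\infty$.
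\end{proof}

\section{Height zero}

\begin{Thm}\label{thm:rational}
For $Q\in\Z[x_1,\ldots,x_m]$ there is an $F\in\cF^c$ such that $\Q\otimes\partial_kF\ne0$ if and only if $Q(k_1,\ldots,k_m)=0$ for some $k_1,\ldots,k_m\ge1$ with $\sum k_i=k$.
\end{Thm}

\begin{proof}
We work in the Verdier quotient of $\cF^c$ by the functors all of whose derivatives are torsion. It has the same objects as $\cF^c$. A map in it is invertible if and only if every $\Q\otimes\partial_k$ inverts it. Consider the self-map
\[
\Phi=\Bigl[\begin{pmatrix}1&0\\0&2\end{pmatrix}\Bigr]+\Bigl[\begin{pmatrix}1&1\\0&2\end{pmatrix}\Bigr]-2\Bigl[\begin{pmatrix}2&0\\0&2\end{pmatrix}\Bigr]+\Bigl[\begin{pmatrix}0&0\\0&1\end{pmatrix}\Bigr]
\]
of $\langle\bS\oplus\bS\rangle$. By \eqref{eq:derivative}, it acts on $(\Q^2)^{\otimes k}$ by a triangular matrix. The diagonal entries are $1$ and $2^{j+1}-2^{k+1}$ for $0\le j<k$. So $\Phi$ is invertible in the quotient.

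Let $v_k=\int_0^1(t,1)^{\otimes k}\,dt\in(\Q^2)^{\otimes k}$. The first two terms of $\Phi$ send $v_k$ to $2^{k+1}$ times the integrals over $[0,\frac12]$ and $[\frac12,1]$. These cancel the third term, so $\Phi v_k=(0,1)^{\otimes k}$. Let $i\colon\bS\to\bS\oplus\bS$ be the second inclusion and let $\mathrm{pr}$ be the first projection. The self-map $\tau=[\mathrm{pr}]\circ\Phi^{-1}\circ[i]$ of $\one$ then acts on $\Q\otimes\partial_k\one$ by $\int_0^1t^k\,dt=1/(k+1)$.

Apply the zigzag defining $\tau$ in the $j$-th factor of $\one(m)$. By \eqref{eq:leibniz}, we get a self-map $\tau_j$ of $\one(m)$ in the quotient. On the summand indexed by a surjection with fibres of sizes $k_1,\ldots,k_m$, it acts by $1/(k_j+1)$. In particular $\tau_j$ is invertible. Fix an order for the factors of each monomial of $Q$, and let $F$ be the cone of
\[
Q(\tau_1^{-1}-1,\ldots,\tau_m^{-1}-1)\colon\one(m)\to\one(m).
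\]
This map acts on the same summand by $Q(k_1,\ldots,k_m)$, which proves the theorem.
\end{proof}

\begin{Exa}
For $Q=x_2-x_1^2$ we obtain a compact functor whose $k$-th derivative has type $0$ exactly for $k=2,6,12,20,\ldots$, the numbers $j^2+j$. This set is not eventually periodic for any period. For general $Q$, deciding whether all derivatives of $F$ are torsion amounts to deciding whether $Q$ has a zero in positive integers.
\end{Exa}

\end{document}
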